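\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Tg}{T_{\mathrm{gel}}}
\newcommand{\la}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Non-uniqueness after Gelation]{Forward Cascade and Non-uniqueness after Gelation in Smoluchowski's Coagulation Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Smoluchowski's coagulation equation need not determine its solution after gelation. For each $\g\in(1,2]$ we construct a smooth kernel, homogeneous of degree $\g$ and positive on the diagonal, and a finitely supported datum with a continuum of solutions. The branching begins exactly at the gelation time, and we prove that it cannot begin earlier for a general class of gelling kernels. A second example has monodisperse data and a strictly positive, non-homogeneous kernel.
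\end{abstract}

\maketitle

\section{Introduction}

Consider Smoluchowski's coagulation equation
\begin{equation}\label{eq:S}
\dot c_j=\frac12\sum_{i=1}^{j-1}K(i,j-i)c_ic_{j-i}-c_j\sum_{i=1}^\infty K(i,j)c_i,\qquad j=1,2,\dots,
\end{equation}
where $c_j(t)\ge0$ is the concentration of clusters of size $j$ and the symmetric kernel $K\ge0$ is the rate of merging. Write $M_k=\sum_jj^kc_j$. Every merger preserves the mass $M_1$. If $K$ grows fast enough, however, mass cascades to infinite size in finite time. This is called gelation, and
\[
\Tg=\inf\{t\ge0: M_1(t)<M_1(0)\}
\]
is the gelation time. Throughout the paper $1<\g\le2$. Our reference class of kernels is given by
\begin{equation}\label{eq:K}
K(i,j)\le K_1i^{\g-1}j\quad(i\le j),\qquad K(i,j)\ge K_0i^\g\quad(i\le j\le\rho i),
\end{equation}
for some $K_0,K_1>0$ and $\rho>1$. It contains $i^\alpha j^\beta+i^\beta j^\alpha$ when $\alpha,\beta\le1$ and $\alpha+\beta=\g$.

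Global solutions for large families of gelling kernels go back to Leyvraz and Tschudi \cite{LT}. Gelation was established by Jeon \cite{Je} and by Escobedo, Mischler, and Perthame \cite{EMP}; see Fournier \cite{Fo} for homogeneous kernels that are only assumed positive on the diagonal. Norris \cite{No} and Fournier and Lauren\c{c}ot \cite{FL} proved uniqueness for as long as a suitable higher moment is under control. Past gelation, Kokholm \cite{Ko} and Normand and Zambotti \cite{NZ} proved uniqueness for the solvable kernel $K=ij$. It also holds for the diagonal kernel of \cite{Le,BP}, for which the system is triangular. The general question of uniqueness after gelation has stayed open; see \cite{NZ,La}, and \cite{MN}, where it is singled out as a central gap in the theory.

The closest earlier counterexample is due to Norris \cite[Section 3]{No}. His kernel is not homogeneous, and his datum has infinitely many atoms, which react at unboundedly large rates from the outset. His two solutions separate at time zero and both conserve mass. That example does not tell us whether a regular solution can lose uniqueness by gelling.

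We show that it can. The following two theorems are proved in Section 4.

\begin{thm}\label{thm:hom}
For every $\g\in(1,2]$ there are a symmetric kernel $K\in C^\infty((0,\infty)^2)$, homogeneous of degree $\g$, with
\[
K(1,1)>0,\qquad 0\le K(x,y)\le C\min(x,y)^\g,
\]
and a datum supported on five sizes, for which \eqref{eq:S} has a continuum of solutions. All solutions have the same gelation time $\Tg\in(0,\infty)$ and agree on $[0,\Tg]$. Two of them differ at every time in a dense open subset of $(\Tg,\infty)$.
\end{thm}

\begin{thm}\label{thm:mono}
For every $\g\in(1,2]$ there is a symmetric kernel on $\mathbb N^2$ with $0<K(i,j)\le C\min(i,j)^\g$ for which \eqref{eq:S} has two distinct gelling solutions with the monodisperse datum $c_j(0)=\delta_{j1}$.
\end{thm}

The branching time in Theorem \ref{thm:hom} is the earliest possible. Indeed, in Section 2 we identify the gelation time with the lifespan of Norris's strong solution.

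\begin{thm}\label{thm:pre}
Assume \eqref{eq:K}, and let $0<M_k(0)<\infty$ for some $k\ge2$ with $k>\g$. Then all solutions with this datum have the same gelation time $\Tg\in(0,\infty)$ and agree on $[0,\Tg]$. On $[0,\Tg)$ the moment $M_k$ is locally bounded and $M_2(t)\ge K_1^{-1}(\Tg-t)^{-1}$.
\end{thm}

Our method has a parallel in the work of Cheskidov and Zaya \cite{CZ} on the inviscid dyadic model. They showed that the forward cascade enforces a power-law bound that survives blow-up. Their proof takes a Galerkin approximation, rescales time to the turnover time of one shell, and chains differential inequalities for the neighboring shells. A mode that stays large builds up a second mode, which then drains it.

In our construction, the modes built up by shell $n+1$ drain shell $n$. After gelation the forward cascade supplies all high shells at comparable normalized rates, and the shells are forced to be alternately large and small. Since the turnover times are summable, the parity of the truncation reaches a fixed shell in bounded time, however high we truncate. The use of even and odd truncations is taken from Norris's example. Embedding a designed circuit in a quadratic equation is in the spirit of Tao \cite{Ta}.

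\begin{remark}
The kernel of Theorem \ref{thm:hom} vanishes for an open set of ratios $x/y$, and that of Theorem \ref{thm:mono} is not homogeneous. We do not know whether a counterexample can be both homogeneous and strictly positive, and we make no claim about particular physical kernels after gelation.
\end{remark}

\section{Mass Conservation and Uniqueness up to Gelation}

A solution is a sequence of nonnegative continuous functions on $[0,\infty)$, with $M_1$ locally bounded, that satisfies \eqref{eq:S} in integrated form. All our kernels obey a bound $K(i,j)\le K_1ij$, so the series converge. For finitely supported $\psi$,
\begin{equation}\label{eq:weak}
\sum_ii\psi_ic_i(t)-\sum_ii\psi_ic_i(s)=\int_s^t\sum_{i,j}iK(i,j)(\psi_{i+j}-\psi_i)c_ic_j\,dt'.
\end{equation}
In particular $\sum_{i\le N}ic_i$ is non-increasing for each $N$, and so is $M_1$. On $[0,\Tg)$ we may add a constant to $\psi$ in \eqref{eq:weak}.

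We need the case $\varphi(x)=\sqrt{K_1}\,x$ of \cite[Theorem 2.1]{No}. A solution on $[0,T)$ is called strong if $M_2\in L^1_{\mathrm{loc}}([0,T))$.

\begin{thm}[Norris]\label{thm:norris}
Let $K(i,j)\le K_1ij$ and $M_2(0)<\infty$. There is a unique maximal strong solution, defined on $[0,\zeta)$ with $\zeta\ge(K_1M_2(0))^{-1}$. It conserves mass, and every solution with the same datum agrees with it on $[0,\zeta)$.
\end{thm}

The next lemma localizes the gelation estimate of \cite{EMP,Fo} to the tail of the distribution.

\begin{lem}\label{lem:tail}
Assume \eqref{eq:K}, and let $T\le\Tg$ be finite. Then
\[
\sum_{i\ge R}ic_i(s)\le\frac{C}{R^{\g-1}(T-s)},\qquad R\ge1,\quad 0\le s<T,
\]
where $C$ depends only on $K_0$, $\rho$, and $\g$.
\end{lem}

\begin{proof}
Let $a=\g-1$ and $H(t)=\sum_{i\ge R}ic_i(t)$. Since mass is conserved, $H$ is continuous and non-decreasing on $[0,T)$. Take $\psi_i=\min(1,(R/i)^{a/2})$. Identity \eqref{eq:weak} holds for $(\psi-\eta)_+$ with $\eta>0$, and hence for $\psi$ by monotone convergence. Its left side is at least $-H(t)$ for $s\le t<T$.

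Let $\mu_m$ be the mass in the block $[R\rho^m,R\rho^{m+1})$. For $i,j$ in this block,
\[
K(i,j)/j\ge K_0\rho^{-1}(R\rho^m)^a,\qquad
\psi_i-\psi_{i+j}\ge\rho^{-(m+1)a/2}\bigl(1-(1+\rho^{-1})^{-a/2}\bigr).
\]
Keeping only such pairs and using the Cauchy--Schwarz inequality, we get
\[
H(t)\ge c'R^a\int_s^t\sum_{m\ge0}\rho^{ma/2}\mu_m^2\,dt'\ge cR^a\int_s^tH^2\,dt'.
\]
Thus $z(t)=H(s)+cR^a\int_s^tH^2$ satisfies $z\le2H$, and so $\dot z\ge cR^az^2/4$. As $z$ is finite on $[s,T)$, this forces $cR^aH(s)(T-s)\le4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pre}]
Take any solution. Theorem \ref{thm:norris} gives $\Tg\ge\zeta>0$, and Lemma \ref{lem:tail} with $R=1$ and $s=0$ gives $\Tg<\infty$.

Let $\psi_i=\min(i,N)^{k-1}$ and $E=\sum_ii\psi_ic_i$. Only terms with $i<N$ appear on the right of \eqref{eq:weak}. For these, $\psi_{i+j}-\psi_i$ is at most $Cji^{k-2}$ if $j\le i$, and at most $C\psi_j$ if $j>i$. By \eqref{eq:K}, almost everywhere on $[0,\Tg)$,
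\[
\dot E\le CE\sum_{i<N}i^\g c_i .
\]
The block $2^l\le i<2^{l+1}$ contributes at most $C/(\Tg-t)$ to the last sum, by Lemma \ref{lem:tail}. It also contributes at most $2^{-l(k-\g)}E$. As in \cite{BKM}, we use the first bound when $2^{l(k-\g)}\le e+E$ and the second otherwise. This gives
\[
\dot E\le C\Bigl(1+\frac1{\Tg-t}\Bigr)E\log(e+E),
\]
with $C$ independent of $N$. Letting $N\to\infty$ after integration, we see that $M_k$ is locally bounded on $[0,\Tg)$. The solution is therefore strong there, and $\Tg=\zeta$. Agreement at $\Tg$ follows from continuity. The lower bound on $M_2(t)$ follows from Theorem \ref{thm:norris} started at time $t$.
\end{proof}

\section{The Forward Cascade and the Truncated Shell Model}

Let $v\ge0$, $\beta\ge0$, and $\omega,h>0$. Comparison with the $\coth$ and $\tanh$ solutions of the Riccati equation shows that
\begin{equation}\label{eq:ric}
\begin{aligned}
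\dot v\le\omega(\beta^2-v^2)\ \text{ on }[t-h,t]&\quad\Longrightarrow\quad v(t)\le\beta+(\omega h)^{-1},\\
\dot v\ge\omega(\beta^2-v^2)\ \text{ on }[t-h,t]&\quad\Longrightarrow\quad v(t)\ge\beta-(\omega h)^{-1}.
\end{aligned}
\end{equation}

Both examples are driven by the cascade
\begin{equation}\label{eq:u}
\dot u_n=\la^n(u_{n-1}^2-u_n^2),\qquad u_n(0)=\delta_{n0}\quad(n\ge0),\qquad u_{-1}=0,
\end{equation}
which is a normalized form of the diagonal model of \cite{Le,BP}. By scalar comparison and induction on $n$, nonnegative supersolutions of \eqref{eq:u} lie above the solution.

\begin{lem}\label{lem:u}
Let $\la\ge\la_*:=2^{(\g-1)/4}$. There are constants $B,B_1\ge1$, depending only on $\g$, and a time $T\in[0,B]$ with the following properties.
\begin{enumerate}
\item[(i)] For all $n$ we have $0\le u_n\le1$, and $u_n(t)\ge\frac1{2(1+t)}$ for $t\ge B$.
\item[(ii)] For all $n$ and $t<T$,
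\[
\la^nu_n(t)\le\frac B{T-t},\qquad\la^n\int_0^t(u_{n-1}^2+u_n^2)\,dt'\le B_1u_n(t).
\]
\item[(iii)] Let $\Omega$ be the set of $t>T$ that have a neighborhood on which $U/2\le u_n\le U$ for some constant $U>0$ and all large $n$. Then $\Omega$ is open and dense in $(T,\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
\textit{Step 1:} The cascade reaches every shell.

The bounds $0\le u_n\le1$ follow by induction. Let $v_n=(1+t)u_n$, and let a prime denote the derivative in $\log(1+t)$. Then $v_0=1$ and
\[
v_n'=v_n+\la^n(v_{n-1}^2-v_n^2),\qquad v_n(0)=0\qquad(n\ge1).
\]
Put $E=\sum_{n\ge1}\la_*^{-n/2}$. Drop the term $v_n$ and apply \eqref{eq:ric} successively for $n=1,2,\dots$, with $h=2E\la^{-n/2}$. The waiting times add up to at most $2E^2$ and the losses to at most $1/2$. This proves (i) with $B=e^{2E^2}$.

Differentiating the equation for $v_n$ shows by induction that $v_n'\ge0$. Hence
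\begin{equation}\label{eq:onesided}
\dot u_n\ge-1.
\end{equation}

\textit{Step 2:} Bounds before $T$.

If $u_m(s)=\beta>0$, comparison gives
\begin{equation}\label{eq:restart}
u_{m+n}(t)\ge\beta u_n\bigl(\la^m\beta(t-s)\bigr),\qquad n\ge0,\quad t\ge s.
\end{equation}
Define
\[
T=\inf\Bigl\{s+\frac B{\la^mu_m(s)}:\ m\ge0,\ s\ge0,\ u_m(s)>0\Bigr\}.
\]
Then $T\le B$, and the first bound in (ii) holds by definition. The function $z=\la^nu_n$ satisfies $\dot z\ge-z^2$. So for $s\le t<T$ with $z(s)>0$,
\[
\frac1{z(t)}\le\frac1{z(s)}+t-s\le\frac{1+B}{z(s)}.
\]
It follows that
\[
\int_0^tz^2\,ds\le\int_0^\infty\min\bigl((1+B)z(t),B/r\bigr)^2dr=2B(1+B)z(t).
\]
For $n\ge1$ we also have $\la^n\int_0^tu_{n-1}^2=u_n(t)+\la^n\int_0^tu_n^2$. Thus (ii) holds with $B_1=1+4B(1+B)$.

\textit{Step 3:} Bounds after $T$.

Let $I\subset(T,\infty)$ be a compact interval of positive length. By \eqref{eq:restart}, (i), and the definition of $T$, there is $\beta>0$ with $u_n\ge\beta$ on $I$ for all large $n$. By \eqref{eq:onesided}, the variation of each $u_n$ on $I$ is at most $1+2|I|$. Divide $I$ into $Q\ge8(1+2|I|)/\beta$ equal parts. Fix a large $m$ for which
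\[
\eta:=\sum_{n>m}\la^{-n/2}\le\min\Bigl(\frac\beta8,\frac{|I|}{2Q}\Bigr).
\]
On one of the parts, $\beta'\le u_m\le\beta'+\beta/8$ for some $\beta'\ge\beta$. Apply both halves of \eqref{eq:ric} successively for $n>m$, with $h=\la^{-n/2}$. The total waiting time and the total error are at most $\eta$. Hence $\frac78\beta'\le u_n\le\frac54\beta'$ on the second half of that part, for all $n\ge m$. So $I$ meets $\Omega$, which is clearly open.
\end{proof}

We now describe the system that the cascade will drive. Shell $n$ consists of a mode $y_n$ and of $\kappa$ draining modes $x_{n,1},\dots,x_{n,\kappa}$, whose sum is denoted $\bar x_n$:
\begin{equation}\label{eq:shell}
\begin{aligned}
\dot y_n&=\omega_n\bigl(f_n-y_n^2-Ly_n\bar x_n\bigr),\\
\dot x_{n,1}&=\omega_n\bigl(\sigma y_{n+1}^2+e_{n,1}-x_{n,1}^2-Ly_nx_{n,1}\bigr),\\
\dot x_{n,j}&=\omega_n\bigl(pLy_nx_{n,j-1}+e_{n,j}-x_{n,j}^2-Ly_nx_{n,j}\bigr),\qquad2\le j\le\kappa.
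\end{aligned}
\end{equation}
Here $\omega_n>0$ are constants, $f_n$ is the supply, and the $e_{n,j}$ are errors. A draining cluster is formed in shell $n+1$ and can absorb up to $\kappa$ clusters from shell $n$. Given $b\in(0,1/2]$, set
\begin{equation}\label{eq:const}
\kappa=\lceil2000/b^2\rceil,\qquad\ep=\kappa^{-2},\qquad L=4\kappa^3.
\end{equation}
Note that $\ep<b/2$.

\begin{thm}\label{thm:alt}
Let $1-\frac1{2\kappa}\le p\le1$ and $\frac1{16}\le\sigma\le\frac18$. There is $\tau$, depending only on $b$, with the following property. Suppose that nonnegative $C^1$ functions solve \eqref{eq:shell} on $[s,t]$ for $n_*\le n\le N$, with $y_{N+1}=0$, and that
\[
b^2\le f_n\le2,\qquad\sum_j|e_{n,j}|\le\ep^2,\qquad\tau\sum_{n=n_*}^N\omega_n^{-1}\le t-s.
\]
Then, for $n_*\le n\le N$, we have $y_n(t)\ge b/2$ if $N-n$ is even and $y_n(t)\le\ep$ if $N-n$ is odd.
\end{thm}

\begin{proof}
Fix $n$, rescale time so that $\omega_n=1$, and omit the index $n$. Below, ``eventually'' means after a waiting time depending only on $b$, and from then until the end of the interval.

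\textit{Step 1:} A combination from which $L$ cancels.

Let $\beta_j=1+p+\dots+p^{\kappa-j}$ for $j\le\kappa$, and $\beta_{\kappa+1}=0$. For $j\le\kappa$ we have $\beta_j-p\beta_{j+1}=1$ and $1\le\beta_j\le\kappa$. Also $\beta_1\ge\kappa/2$. Put $V=\sum_j\beta_jx_j$ and $z=y-V$. The terms containing $L$ contribute $-Ly\bar x$ to both $\dot y$ and $\dot V$. Therefore
\begin{equation}\label{eq:z}
\dot z=f-y^2-\beta_1\sigma y_{n+1}^2-\sum_j\beta_je_j+\sum_j\beta_jx_j^2.
\end{equation}

\textit{Step 2:} If $y_{n+1}\le\ep$ on an interval, then eventually $y\ge b/2$.

Summing the equations for the $x_j$ gives $\dot{\bar x}\le2\ep^2-\bar x^2/\kappa$. By \eqref{eq:ric}, eventually $\bar x\le2\sqrt\kappa\,\ep$. Then $V\le2\kappa^{-1/2}\le b/6$ and $z\ge-b/6$. From then on, whenever $z\le b/2$ we have $y\le2b/3$, and \eqref{eq:z} gives
\[
\dot z\ge b^2-\tfrac49b^2-2\kappa\ep^2\ge b^2/2.
\]
So eventually $y\ge z\ge b/2$.

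\textit{Step 3:} If $y_{n+1}\ge b/2$ on an interval, then eventually $y\le\ep$.

Since $\dot y\le2-y^2$, eventually $z\le y\le2$. From then on, whenever $z\ge-1$ we have $V\le3$, and so $\sum_j\beta_jx_j^2\le V^2\le9$. At such times
\[
\dot z\le2-\frac{\kappa b^2}{128}+\kappa\ep^2+9\le-1.
\]
Hence eventually $z\le-1$, so that $V\ge1$ and $\bar x\ge1/\kappa$. Now $\dot y\le2-4y/\ep$, and eventually $y\le\ep$.

\textit{Step 4:} Induction from the top shell.

Let $\tau$ bound the total waiting time in each of Steps 2 and 3. Start from $y_{N+1}=0$ and apply the two steps alternately. In the original time variable, the asserted bound for $y_n$ holds on $[s+\tau\sum_{m=n}^N\omega_m^{-1},t]$.
\end{proof}

\section{Non-uniqueness}

We begin with the monodisperse example, in which each mode of \eqref{eq:shell} is carried by a single size.

\begin{proof}[Proof of Theorem \ref{thm:mono}]
\textit{Step 1:} The kernel.

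Set $\la=2^{(\g-1)/2}$, $q=2^{-(\g+1)/2}$, and $\ell=1/(4B)$. The function $\phi(t)=(1-e^{-2\ell t})/(2\ell)$ increases to $2B$. Choose $s$ with $\phi(s)=B$, and put
\[
t_*=s+1,\qquad b=\frac{e^{-2\ell t_*}}{4(1+t_*)}.
\]
Take $\kappa,\ep,L$ from \eqref{eq:const}, and fix $n_0$ with $4^{n_0}>2\kappa+2$. For $n\ge n_0$ and $1\le j\le\kappa+1$ let
\[
Y_n=4^n+1,\qquad X_{n,j}=(j+7)4^n+j+1.
\]
Then $2Y_{n+1}=X_{n,1}$ and $X_{n,j}+Y_n=X_{n,j+1}$.

The sizes $2^m$, $Y_n$, and $X_{n,j}$ with $j\le\kappa$ are distinct. They also differ from the by-products $2Y_{n_0}$, $X_{n,\kappa+1}$, and $2X_{n,j}$ with $j\le\kappa$. To see this, compare residues modulo $4^{n_0}$. The only case that is not immediate is $2X_{n,j}=X_{n',2j+1}$. It would make $(2j+14)/(2j+8)$ a power of $4$, which is impossible.

Let $K(i,j)=K'(i,j)+\ell e^{-i-j}$, where $K'$ is symmetric and vanishes except for
\begin{gather*}
K'(2^m,2^m)=2^{\g m},\qquad K'(1,4^n)=\ell,\\
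K'(Y_n,Y_n)=K'(X_{n,j},X_{n,j})=4^{\g n},\qquad K'(Y_n,X_{n,j})=L4^{\g n},
\end{gather*}
with $m\ge0$, $n\ge n_0$, and $j\le\kappa$. Then $0<K(i,j)\le C\min(i,j)^\g$.

Define $K^N$ by keeping the entries of $K'$ with $m\le2N$ and $n\le N$, and keeping the exponential term only when both sizes are at most $N$. Equation \eqref{eq:S} with kernel $K^N$ and monodisperse datum is a finite system. It has a global nonnegative solution $c^N$ of mass one. In particular $\sum_ic_i^N\le1$.

\textit{Step 2:} The supply.

Write $c^N_{2^m}=q^mv_m$ and $v_{-1}=0$. For $m\le2N$,
\[
-2\ell v_m\le\dot v_m-\la^m(v_{m-1}^2-v_m^2)\le\la^m\ell\,2^me^{-2^m}.
\]
Since $v_0\le1$, the upper bound gives $v_m^2\le1+\sum_{l\ge1}2^le^{-2^l}\le2$. The lower bound says that $e^{2\ell t}v_m$ is a supersolution of \eqref{eq:u} in the time variable $\phi(t)\le t$. By Lemma \ref{lem:u}(i),
\begin{equation}\label{eq:supply}
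2b\le v_m\le\sqrt2\quad\text{on }[s,t_*],\qquad m\le2N.
\end{equation}

\textit{Step 3:} Two limits.

For $n_0\le n\le N$ write
\[
c^N_{Y_n}=\sqrt\ell\,(2^{-\g}q)^ny_n,\qquad c^N_{X_{n,j}}=\sqrt\ell\,(2^{-\g}q)^nx_{n,j}.
\]
These functions solve \eqref{eq:shell} with $y_{N+1}=0$, $\omega_n=\sqrt\ell\,\la^n$, $p=1$, and $\sigma=2^{-\g-2}$. The quantities $f_n-v_0v_{2n}$ and $e_{n,j}$ come from the exponential term, and are at most $q^{-2n}e^{-4^n}$ in absolute value. On $[s,t_*]$ we have $4b^2\le v_0v_{2n}\le\sqrt2$. So Theorem \ref{thm:alt} applies there with an even $n_*$ independent of $N$. It gives $y_{n_*}(t_*)\ge b/2$ for even $N\ge n_*$, and $y_{n_*}(t_*)\le\ep$ for odd $N\ge n_*$.

For each $j$, the functions $c_j^N$ are bounded and Lipschitz uniformly in $N$, and $\sum_{i>R}K^N(i,j)c_i^N\le Cj^\g/R$. By the Arzel\`a--Ascoli theorem, a subsequence of the even approximations and a subsequence of the odd ones converge to solutions of \eqref{eq:S}. The two limits differ at time $t_*$.

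Finally, take $\psi_i=\mathbf 1_{i\le2^m}$ in \eqref{eq:weak} and keep only the pair $i=j=2^m$. By \eqref{eq:supply}, both limits satisfy $\sum_{i\le2^m}ic_i(t_*)\le1-4b^2$ for every $m$. So both gel.
\end{proof}

For a homogeneous kernel the rates at different scales are tied together, and $K(1,1)>0$ forces every size to react with itself. We therefore carry each mode by a group of five nearby sizes. The reactions within a group can be tuned freely, and this leads to the main result.

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Take $b=1/2$ in \eqref{eq:const}, and let $p=1-\frac1{2\kappa}$. In this proof $i$ and $i'$ range over $\mathbb Z/5\mathbb Z$.

\textit{Step 1:} Linear forms.

Define linear forms in $\xi=(\xi_i)$ by
\[
A_i=\xi_i,\qquad Y_i=A_i+A_{i+1},\qquad X_i^1=Y_i+Y_{i+1},\qquad X_i^{j+1}=X_i^j+\tfrac12Y_i,
\]
where $1\le j\le\kappa$. We call $A,Y,X^1,\dots,X^\kappa$ the active groups. The inactive forms are the $X_i^{\kappa+1}$ and, for $j\le\kappa$,
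\[
A_i+A_{i+2},\quad Y_i+Y_{i+2},\quad X_i^j+X_{i+2}^j,\quad X_i^j+\tfrac12Y_{i+2},\quad X_i^j+\tfrac12Y_{i+3}.
\]
In the coordinates $(\xi_i,\dots,\xi_{i+4})$, the forms $A_i$, $Y_i$, $X_i^j$ and the five forms just displayed are proportional, in this order, to
\begin{gather*}
(1,0,0,0,0),\quad(1,1,0,0,0),\quad(j+1,j+3,2,0,0),\quad(1,0,1,0,0),\quad(1,1,1,1,0),\\
(j+1,j+3,j+3,j+3,2),\quad(j+1,j+3,3,1,0),\quad(j+1,j+3,2,1,1).
\end{gather*}
Hence no two members of the finite set $\mathcal F$ of active and inactive forms are proportional.

\textit{Step 2:} Weights.

For $P\in\{A,Y,X^1,\dots,X^{\kappa+1}\}$ let $w_i^P=P_i^{-\g}/\sum_{i'}P_{i'}^{-\g}$. At $\xi=\mathbf1=(1,\dots,1)$ all weights equal $1/5$. We claim that the following nonnegative $5\times5$ matrices exist when $\xi$ is near $\mathbf1$.

First, for each active group $P$, there is a symmetric $J^P$ with zero diagonal and row sums $w_i^P$, such that
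\[
J^A_{i,i+1}=\tfrac14w_i^Y,\qquad J^Y_{i,i+1}=\tfrac14w_i^{X^1},\qquad J^{X^j}_{i,i+1}=0.
\]
The unknown entries $J^P_{i,i+2}$ sit on the edges of a cycle of odd length, so the row sums determine them uniquely and continuously. At $\xi=\mathbf1$ they equal $1/20$ or $1/10$. They are thus positive nearby.

Second, for each $j\le\kappa$, there is a matrix $G^j$ supported on $i'\in\{i,i+2,i+3\}$, with row sums $w_i^{X^j}$, column sums $w_{i'}^Y$, and $G^j_{ii}=pw_i^{X^{j+1}}$. The unknown entries sit on the edges of a connected bipartite graph. So the linear map to their row and column sums is onto the pairs of vectors with equal totals. Both required totals are $1-p$. At $\xi=\mathbf1$ we may take all unknown entries equal to $(1-p)/10$, and a linear right inverse gives a positive solution nearby.

\textit{Step 3:} The kernel.

Consider the polynomials $FH'-2^mF'H$, with $F,H,F',H'\in\mathcal F$ and $m\in\mathbb Z$. By Step 1 and unique factorization, such a polynomial is identically zero only if $m=0$ and either $(F,H)=(F',H')$, or $F=H$ and $F'=H'$. Only finitely many of the others have zeros in $[\frac23,\frac43]^5$. Choose a rational $\xi$ in this cube, close enough to $\mathbf1$ for Step 2, at which none of them vanishes. Multiply $\xi$ by an integer so that all forms take integer values. This changes neither weights nor ratios.

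Let $S=\{2^nF(\xi):F\in\mathcal F,\ n\ge0\}$. Each element of $S$ has a unique form $F$ and a unique level $n$. If two elements have different forms, their ratio is not a power of two, and it determines both forms and the difference of the levels. Moreover, the logarithms of the ratios form a locally finite set. We can therefore choose an even $h\in C_c^\infty(\mathbb R)$ with $h\ge0$ such that
\[
K(x,y)=(xy)^{\g/2}h\bigl(\log(x/y)\bigr)
\]
satisfies
\begin{equation}\label{eq:rates}
K(x,x)=K_*x^\g,\qquad K(P_i,P_{i'})=\frac{r_PJ^P_{ii'}}{w_i^Pw_{i'}^P},\qquad K\bigl(X_i^j,\tfrac12Y_{i'}\bigr)=\frac{rG^j_{ii'}}{w_i^{X^j}w_{i'}^Y},
\end{equation}
and vanishes on all pairs from $S$ that do not arise from these by dilation and symmetry. In the second formula $P$ is active and $i\ne i'$. In the third, $j\le\kappa$. The set $S$ is closed under the reactions with positive rate.

It remains to fix the positive constants in \eqref{eq:rates}. Put $d_P=K_*/\sum_iP_i^{-\g}$, so that $K(P_i,P_i)w_i^P=d_P$. For $0<\ell\le1/4$, choose $K_*$ so that $d_A=1-\ell$, and set
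\[
r_A=\ell,\qquad\theta=\frac{1-\ell}2,\qquad\la=(2^\g\theta)^{1/2},\qquad q=\frac\theta\la.
\]
For all $F\in\mathcal F$ we have $K(F,F)\le\sum_i(F/\xi_i)^\g\le D$, with $D$ independent of $\ell$. Fix $\ell$ so small that
\begin{equation}\label{eq:ell}
\la\ge\la_*,\qquad8DB_1^2\ell\le1.
\end{equation}
Next let $r_Y=R-d_Y$, $r_{X^j}=2^{-\g}R-d_{X^j}$, and $r=2^{-\g}LR$. We take $R$ so large that $r_Y\ge2R/3$, every $r_{X^j}$ is positive, and the numbers
\[
\delta_0=\frac{d_Y}{2\theta R},\qquad\delta_j=\frac{2^\g d_{X^j}}{2\theta R}\quad(1\le j\le\kappa)
\]
are at most $\kappa^{-6}$.

The kernel is smooth, homogeneous, and positive on the diagonal. It is at most $C\min(x,y)^\g$ because $h$ has compact support. In particular it satisfies \eqref{eq:K}. The datum is $c_{\xi_i}(0)=w_i^A$, with all other concentrations zero.

\textit{Step 4:} Reduction to the shell model.

We look for solutions supported on $S$ with
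\[
c_{2^nA_i}=w_i^A\hat a_n,\qquad c_{2^nY_i}=w_i^Y\hat y_n,\qquad c_{2^nX_i^j}=w_i^{X^j}\hat x_{n,j}.
\]
By Step 2, every term in the equation for an active size $2^nP_i$ is $w_i^P$ times a quantity independent of $i$. With $k_n=2^{\g n}$, and with hatted quantities of negative level set to zero, these equations are
\begin{align*}
\dot{\hat a}_n&=\theta k_{n-1}\hat a_{n-1}^2-k_n\hat a_n^2,\\
\dot{\hat y}_n&=\tfrac\ell4k_n\hat a_n^2+\tfrac12d_Yk_{n-1}\hat y_{n-1}^2-Rk_n\hat y_n^2-rk_{n+1}\hat y_n\sum_j\hat x_{n+1,j},\\
\dot{\hat x}_{n,j}&=k_ng_{n,j}+\tfrac12d_{X^j}k_{n-1}\hat x_{n-1,j}^2-2^{-\g}Rk_n\hat x_{n,j}^2-rk_n\hat y_{n-1}\hat x_{n,j}.
\end{align*}
Here $g_{n,1}=\frac14r_Y\hat y_n^2$, and $g_{n,j}=pr\hat y_{n-1}\hat x_{n,j-1}$ for $j\ge2$. Let $\alpha=(\ell/(4R))^{1/2}$ and substitute
\[
\hat a_n=q^nu_n,\qquad\hat y_n=\alpha q^ny_n,\qquad\hat x_{n+1,j}=\alpha q^nx_{n,j}.
\]
Since $k_nq^{2n}=\theta^n$, the first equation becomes \eqref{eq:u}. The others become \eqref{eq:shell} with
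\begin{equation}\label{eq:coef}
\omega_n=R\alpha\la^n,\quad\sigma=\frac{\theta r_Y}{4R},\quad f_n=u_n^2+\delta_0y_{n-1}^2,\quad e_{n,j}=\delta_jx_{n-1,j}^2.
\end{equation}
The unknowns are $y_n$ for $n\ge0$ and $x_{n,j}$ for $n\ge-1$, with $y_{-1}=x_{-2,j}=0$. They vanish at time zero. Note that $\frac1{16}\le\sigma\le\frac18$.

Every nonnegative solution of this system gives a solution of \eqref{eq:S}. Indeed, an inactive size $m\in S$ reacts only with itself. Its equation has the form $\dot c_m=F_m-K(m,m)c_m^2$, where $F_m\ge0$ depends only on smaller sizes. We solve these equations globally, in increasing order of $m$. All sums in \eqref{eq:S} are finite, so the truncated masses are non-increasing and $M_1$ is bounded.

\textit{Step 5:} Solutions of either parity.

Let $T$ and $\Omega$ be as in Lemma \ref{lem:u}. Call a solution even at time $t$ if $y_n(t)>y_{n\pm1}(t)$ for all large even $n$, and define odd in the same way. No solution is both. We claim that any nonnegative data for $(y,x)$ at any time $t_1\ge0$ launch a solution that is even at every $t\in\Omega\cap(t_1,\infty)$, and another that is odd at every such $t$.

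Truncate \eqref{eq:shell}, \eqref{eq:coef} to $n\le N$ by setting $y_{N+1}=0$. The truncated system preserves nonnegativity, and
\begin{equation}\label{eq:upper}
\begin{aligned}
\dot y_n&\le\omega_n\bigl(u_n^2+\kappa^{-6}y_{n-1}^2-y_n^2\bigr),\\
\dot{\bar x}_n&\le\omega_n\bigl(\tfrac18y_{n+1}^2+\kappa^{-6}\bar x_{n-1}^2-\kappa^{-1}\bar x_n^2\bigr).
\end{aligned}
\end{equation}
By induction on $n$, each $y_n$ is bounded uniformly in time and in $N$. The same then follows for each $\bar x_n$. So the approximations are global. Along subsequences of even and of odd $N$, they converge componentwise and locally uniformly to solutions.

Fix $t\in\Omega$ with $t>t_1$. Choose $s\in(t_1,t)$, $U>0$, and $n_0\ge1$ such that $U/2\le u_n\le U$ on $[s,t]$ for $n\ge n_0$. Dividing $u$, $y$, and $x$ by $U$ only multiplies the $\omega_n$ by $U$, so we may assume $U=1$. Increase $n_0$ until
\[
(4+\kappa+\tau)\Sigma\le t-s,\qquad\text{where }\Sigma=\sum_{n\ge n_0}\omega_n^{-1}.
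\]

For $n\ge n_0$, \eqref{eq:ric} and \eqref{eq:upper} show that $y_{n-1}\le\beta$ implies $y_n\le\frac54+\frac\beta4$ after a wait of $4/\omega_n$. Iterate this from the bound on $y_{n_0-1}$. We obtain $n_1$, independent of $N$, such that $y_n\le2$ on $[s+4\Sigma,t]$ for $n\ge n_1$.

On that interval and for such $n$, the bound $\bar x_{n-1}\le\beta$ implies $\bar x_n\le\sqrt\kappa+\frac\beta4$ after a wait of $\kappa/\omega_n$. Iterating again, we obtain $n_2\ge n_1$, independent of $N$, such that $\bar x_n\le2\sqrt\kappa$ on $[s+(4+\kappa)\Sigma,t]$ for $n\ge n_2$.

On this last interval, for $n>n_2$,
\[
\tfrac14\le f_n\le2,\qquad\sum_j|e_{n,j}|\le4\kappa^{-5}\le\ep^2.
\]
Theorem \ref{thm:alt} now gives $y_n(t)\ge1/4$ or $y_n(t)\le\ep$ for $n_2<n\le N$, according as $N-n$ is even or odd. These bounds pass to the two limits, and the claim follows.

Taking $t_1=0$ gives two solutions of \eqref{eq:S} that differ throughout $\Omega$. For each $t_1\ge T$ we can also follow the even solution until $t_1$ and continue with an odd one. Since $\Omega$ is dense in $(T,\infty)$, different values of $t_1$ give different solutions. By Theorem \ref{thm:pre}, all solutions have the same $\Tg>0$ and agree up to that time. Hence $\Tg\le T$.

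\textit{Step 6:} No mass is lost before $T$.

Take one of the solutions above. Let $q^nW_n$ be the total concentration of the sizes of level $n$ whose form is not one of the $A_i$, and let $W_{-1}=0$. Reactions between different members of $A$ create such clusters at rate $\frac\ell2\theta^nu_n^2$. Diagonal reactions at level $n-1$ create them at rate at most $\frac12D\theta^{n-1}W_{n-1}^2$. Any other reaction that creates such a cluster also consumes one. Therefore
\[
\dot W_n\le\la^n\bigl(\ell u_n^2+2DW_{n-1}^2\bigr),\qquad W_n(0)=0.
\]
If $W_{n-1}\le2B_1\ell u_{n-1}$ on $[0,T)$, then Lemma \ref{lem:u}(ii) and \eqref{eq:ell} give
\[
W_n\le B_1\bigl(\ell+8DB_1^2\ell^2\bigr)u_n\le2B_1\ell u_n\quad\text{on }[0,T).
\]
So this bound holds for all $n$. Since $q/\la=2^{-\g}$, Lemma \ref{lem:u}(ii) now yields $c_m(t)\le Cm^{-\g}/(T-t)$ for all $m\in S$.

The set $S$ has a bounded number of elements in each dyadic block, and only comparable sizes react. Hence the mass flux through size $N$ satisfies
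\[
\sum_{m\le N<m+m'}mK(m,m')c_mc_{m'}\le\frac{CN^{1-\g}}{(T-t)^2}.
\]
Take $\psi_m=\mathbf1_{m\le N}$ in \eqref{eq:weak} and let $N\to\infty$. We find that mass is conserved on $[0,T)$. Thus $\Tg=T$, and $\Omega$ is the required dense open subset of $(\Tg,\infty)$.
\end{proof}

\end{document}
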